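\documentclass[10pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cp}{\mathrm{Cap}}

\title{The Pohozaev identity is the only obstruction to the purely critical problem in dimension four}
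\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the purely critical problem
$$-\Delta u=u^3\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,$$
in an arbitrary bounded smooth domain $\Omega\subset\R^4$. By the Pohozaev identity, there is no nontrivial solution if some conformal Killing field has a nonnegative normal component on $\partial\Omega$ which is not identically zero.

We prove that in every other domain the problem has infinitely many sign-changing solutions. No symmetry, topological or smallness assumption is made. In particular, this holds in every noncontractible domain.

The same criterion decides the solvability of the weakly coupled critical system, for all couplings that allow synchronized solutions.
\end{abstract}

\section{Introduction}

We consider the purely critical problem
\begin{equation}\label{eq:problem}
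-\Delta u=|u|^{2^*-2}u,\qquad u\in D^{1,2}_0(\Omega),
\end{equation}
where $\Omega$ is a bounded smooth domain in $\R^N$, $N\geq3$, and $2^*:=\frac{2N}{N-2}$. This is the Dirichlet problem for the Yamabe equation. It also governs the synchronized states of the critical systems which model mixtures of Bose-Einstein condensates.

Whether \eqref{eq:problem} has a nontrivial solution depends on the domain, and describing this dependence is an old problem; see \cite{b}. Pohozaev \cite{p} found that starshaped domains carry no solution, whereas Bahri and Coron \cite{bc} obtained a positive solution whenever $\widetilde H_*(\Omega;\Z_2)\neq0$. Topology is not the whole answer, because Dancer \cite{da1}, Ding \cite{di} and Passaseo \cite{pa} found solutions in certain contractible domains. Many solutions are known to exist in domains with a small hole \cite{gmp} and in domains with enough symmetries \cite{cf0}. Clapp and Faya \cite{cf}, who extended the latter result to systems, point out that multiplicity in a general domain is largely open.

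Our aim is to settle both questions, existence and multiplicity, when $N=4$.

Let $\mathfrak g$ be the space of conformal Killing fields of $\R^4$. It has dimension $15$ and consists of the fields
$$X(x)=a+cx+Ax+2(b\cdot x)x-|x|^2b,\qquad a,b\in\R^4,\quad c\in\R,\quad A^T=-A.$$
We call $\Omega$ \emph{conformally starshaped} if some $X\in\mathfrak g$ satisfies
$$X\cdot\nu\geq0\quad\text{and}\quad X\cdot\nu\not\equiv0\qquad\text{on }\partial\Omega,$$
where $\nu$ is the outer unit normal. It is known that Pohozaev's argument extends to these domains; see Reichel \cite{r}. We prove the converse.

\begin{theorem}\label{thm:main}
For a bounded smooth domain $\Omega$ in $\R^4$ the following statements are equivalent:
\begin{itemize}
\item[(a)] $\Omega$ is not conformally starshaped.
\item[(b)] Problem \eqref{eq:problem} has a nontrivial solution.
\item[(c)] Problem \eqref{eq:problem} has a sequence $(u_n)$ of sign-changing solutions such that $\int_\Omega|\nabla u_n|^2\to\infty$.
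\end{itemize}
\end{theorem}

So solvability is decided by a system of linear inequalities in $15$ unknowns. One should expect neither positivity nor an energy bound in a statement of this kind. Dancer \cite{da2} showed that nearly starshaped domains have no positive solution, and for $N\geq5$ there are nonstarshaped domains with no solution below a prescribed energy \cite{ccl}.

The homological hypothesis of Bahri and Coron leaves out the domains which are acyclic but not simply connected, and there are such domains in $\R^4$. The next result includes them.

\begin{corollary}\label{cor:top}
If a bounded smooth domain $\Omega$ in $\R^4$ is not contractible, then problem \eqref{eq:problem} has infinitely many sign-changing solutions.
\end{corollary}

Our last result concerns the system studied in \cite{cf}, namely,
\begin{equation}\label{eq:system}
\begin{cases}
-\Delta u=\mu_1u^3+\lambda\alpha|u|^{\alpha-2}|v|^\beta u,\\
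-\Delta v=\mu_2v^3+\lambda\beta|u|^\alpha|v|^{\beta-2}v,\\
u,v\in D^{1,2}_0(\Omega),
\end{cases}
\end{equation}
with $\mu_1,\mu_2>0$, $\lambda\in\R$, $\alpha,\beta>1$ and $\alpha+\beta=4$.

\begin{theorem}\label{thm:system}
Let $\Omega$ be a bounded smooth domain in $\R^4$. If $\Omega$ is conformally starshaped, then \eqref{eq:system} has only the trivial solution. If it is not, and
$$\mu_1r^2+\lambda\alpha r^{\alpha-2}=\mu_2+\lambda\beta r^\alpha>0\qquad\text{for some }r>0,$$
then \eqref{eq:system} has infinitely many solutions with $u\neq0$ and $v\neq0$.
\end{theorem}

For $\lambda>0$ this hypothesis is assumption $(A)$ of \cite{cf}. For $\alpha=\beta=2$ it holds if $-\sqrt{\mu_1\mu_2}<2\lambda<\min\{\mu_1,\mu_2\}$ or $2\lambda>\max\{\mu_1,\mu_2\}$. We do not address the question, raised in \cite{cf}, of positive solutions for all $\lambda<0$.

Let us describe the proof of Theorem \ref{thm:main}. By conformal invariance, we may regard $\Omega$ as the complement of a tiny hole, which we insert in an entire solution. If, at the scale of the hole, that solution is close to a small multiple of a harmonic polynomial $q$, then the cost of the hole is a capacity. Under assumption (a), Runge approximation provides a $q$ for which this cost has a local minimum among the conformal images of the hole. We therefore need a stable entire solution whose Taylor polynomial at a point is prescribed with great accuracy. The difficulty is that the equation has no parameters to adjust.

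We create parameters by means of \emph{necklaces}. A necklace is a chain of $k$ small negative bubbles placed along a closed geodesic of the metric $u^2dx^2$, where $u$ is a solution. Its effect is to add $6\ell^2/k$ to the energy functional, $\ell$ being the length of the geodesic. A necklace also reflects geodesics, so it gives rise to new closed geodesics, which can carry further necklaces. Starting from a symmetric solution with a zero of high order, we build in this way a web of geodesics whose lengths detect all relevant deformations of the solution. The numbers of bubbles along these geodesics are the parameters we need.

Several ideas come from earlier work. A necklace along a great circle of the round sphere is the solution of del Pino, Musso, Pacard and Pistoia \cite{dmpp}, and Musso and Wei \cite{mw} analyzed its linearization with circulant matrices. The use of the number of bubbles as a parameter is due to Wei and Yan \cite{wy}. Sun, Wei and Yang \cite{swy} used a zero of a nodal entire solution to weaken its interaction with the boundary. Our initial solution is of the type found by Clapp \cite{c}, and our treatment of reflections resembles the shadowing of collision chains in \cite{bm}.

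Our estimates rely on the holomorphy of the nonlinearity $u^3$ and on lattice sums which are explicit when $N=4$. We expect Theorem \ref{thm:main} to hold in all dimensions, but we do not prove this.

The paper is organized as follows. Section \ref{sec:setting} contains the variational setting and the choice of $q$. Necklaces are constructed in Section \ref{sec:necklaces}, and the reflection of geodesics is studied in Section \ref{sec:reflection}. In Section \ref{sec:symmetric} we prepare the symmetric solution, and in Section \ref{sec:web} we build the web. The main results are proved in Section \ref{sec:proof}. The Appendix deals with the interaction energy of a chain of bubbles.

\section{The variational setting}\label{sec:setting}

We identify $\R^4\cup\{\infty\}$ with $\Sp^4$, and functions on $\R^4$ with functions on $\Sp^4$ by means of the usual conformal factor. Set $\X:=H^1(\Sp^4)\cap C(\Sp^4)$. An element of $\X$ is called a \emph{solution} if it is a critical point of
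$$J(u):=\int_{\R^4}\Big(\frac12|\nabla u|^2-\frac14u^4\Big).$$
The size of a linear functional is measured by the $\X$-norm of its Riesz representative. Then $J'$ is analytic on $\X$, and $J''(u)$ is a compact perturbation of the identity.

The infinitesimal action of $X\in\mathfrak g$ is $\delta_Xu:=X\cdot\nabla u+\frac14(\mathrm{div}X)u$. If $u$ vanishes on the boundary of a smooth domain $\Omega\subset\Sp^4$, the Pohozaev identity reads
\begin{equation}\label{eq:poho}
\int_\Omega(-\Delta u-u^3)\,\delta_Xu=-\frac12\int_{\partial\Omega}|\partial_\nu u|^2\,X\cdot\nu .
\end{equation}

\begin{proposition}\label{prop:poho}
If $\Omega$ is conformally starshaped, then \eqref{eq:problem} and \eqref{eq:system} have only the trivial solution.
\end{proposition}

\begin{proof}
The potential of \eqref{eq:system} is homogeneous of degree $4$, so the computation behind \eqref{eq:poho} gives $\int_{\partial\Omega}(|\partial_\nu u|^2+|\partial_\nu v|^2)X\cdot\nu=0$. Hence the Cauchy data vanish on an open part of $\partial\Omega$. As $|\Delta u|+|\Delta v|\leq C(|u|+|v|)$, unique continuation gives $u=v=0$. The single equation is a special case.
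\end{proof}

The group generated by inversions preserves both \eqref{eq:problem} and $\mathfrak g$. Sending a point of $\Omega$ to infinity, we may assume that $\Omega=\Sp^4\smallsetminus K$, where $K\subset\R^4$ is compact, has smooth boundary and has connected complement. For a harmonic polynomial $q$ set
$$\Cp_q(K):=\min\Big\{\int_{\R^4}|\nabla w|^2:w\in D^{1,2}(\R^4),\ w=q\text{ on }K\Big\}.$$
Let $\mathfrak m$ be a complement in $\mathfrak g$ of the space of fields which are tangent to $\partial K$.

\begin{lemma}\label{lem:runge}
If $\Omega$ is not conformally starshaped then, for every small enough closed ball $\mathcal B\subset\mathfrak m$ centered at $0$, there is a harmonic polynomial $q$ such that
$$\Cp_q(K)<\min_{X\in\partial\mathcal B}\Cp_q(e^XK).$$
\end{lemma}

\begin{proof}
For every $X\in\mathfrak m\smallsetminus\{0\}$ the function $X\cdot\nu$ changes sign. So, if $\mathcal B$ is small, each set $e^XK$ with $X\in\partial\mathcal B$ has an interior point outside $K$. By compactness, there are $r>0$ and finitely many points $y_i\notin K$ such that each of these sets contains one of the balls $B_r(y_i)$.

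The compact set $K\cup\{y_i\}$ has connected complement. By Walsh's theorem \cite{ag}, a function which is harmonic near such a set is a uniform limit of harmonic polynomials in a neighborhood of it. So we may choose $q$ with $q(y_i)\geq1$ which is as small as we please in a fixed neighborhood of $K$. Then $\Cp_q(K)$ is as small as we please, whereas the Sobolev and mean value inequalities give $\Cp_q(e^XK)\geq cr^2$.
\end{proof}

We will perform several Lyapunov-Schmidt reductions in succession, and the following notion keeps track of them. A \emph{family} is a smooth map $p\mapsto u_p$ from a finite dimensional manifold $P$ to $\X$, together with smoothly varying spaces $E_p$ of smooth functions, called \emph{sources}, such that:
\begin{itemize}
\item[(F1)] $J'(u_p)\in E_p$.
\item[(F2)] The $L^2$-pairing $\langle e,du_p(\dot p)\rangle$ is a duality between $E_p$ and $T_pP$.
\item[(F3)] If $u_p$ is a solution, then $J''(u_p)$ is nondegenerate on the annihilator $N_p$ of $E_p$.
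\end{itemize}
Then $u_p$ is a solution if and only if $p$ is a critical point of $f(p):=J(u_p)$. The family is called \emph{minimizing} if $f$ attains its infimum.

Let $\cR(u)$ be a linear functional which depends smoothly on $u$, with small $C^4$-norm $|\cR|$. For $p$ near a critical point of $f$, there is a unique $\tilde u_p\in u_p+N_p$ close to $u_p$ such that
$$s_p:=J'(\tilde u_p)+\cR(\tilde u_p)\in E_p .$$
Consider the one-form $\Theta[\cR]:=\langle s_p,d\tilde u_p\rangle$. It depends smoothly on $\cR$. If $\cR=\Phi'$, it equals $d[(J+\Phi)(\tilde u_p)]=d[f+\Phi(u_p)]+O(|\Phi'|^2)$. Therefore, for a fixed functional $\Phi$ and small $h>0$,
\begin{equation}\label{eq:Theta}
\Theta[\cR+h\Phi'+\cR_1]=\Theta[\cR]+h\,d[\Phi(u_p)]+O(h^2+h|\cR|+|\cR_1|)\quad\text{in }C^1 .
\end{equation}

We will use two variants. In the first one, $\X$ is replaced by the subspace $\X^G$ of functions which transform under a finite group $G$ of isometries of $\Sp^4$ according to a character $G\to\{\pm1\}$. In the second one, $J$ is replaced by $J+\lambda\cdot\bj$, where $\lambda$ is a small additional parameter and $\bj$ is a vector valued functional which depends only on the restriction of $u$ to a ball. Then $\Theta$ has the additional term $\bj(\tilde u)\cdot d\lambda$, formula \eqref{eq:Theta} holds in the variables $(p,\lambda)$, and the ball is counted as part of the support of the sources.

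\section{Necklaces}\label{sec:necklaces}

\subsection{The local construction}

Let $Q\in\X$ be positive and satisfy $-\Delta Q=Q^3$ near a simple closed geodesic $\gamma:\R/\Z\to\R^4$ of the metric $Q^2dx^2$. (Where $Q$ is negative, all signs are reversed.) We call $\gamma$ \emph{nondegenerate} if its periodic Jacobi fields are the multiples of $\gamma'$. Fix a tubular neighborhood $T$ of $\gamma$, so thin that $\sup_x\int_TQ(y)^2|x-y|^{-2}dy\leq1$, and let $\cG$ be the Dirichlet Green operator of $T$.

For $u$ close to $Q$ in the complexification of $\X$, let $v=v[u]$ be the solution to $-\Delta v=v^3$ in $T$, close to $Q$, with $v=u$ on $\partial T$. It extends holomorphically to a fixed complex neighborhood of $\gamma$. If $\gamma$ is nondegenerate, it continues holomorphically to a closed geodesic $\gamma_u$ of $v^2dx^2$, whose length we denote by $\ell(u)$. For $x\in\C^4$ we write $x^2:=\sum x_l^2$.

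Let $k\in\mathbb N$ and $h:=1/k$. To a configuration $\bz=(a_i,x_i)_{i\in\Z/k\Z}$ we associate the bubbles, or \emph{beads},
$$U_i(x):=\frac{\sqrt8\,\delta_i}{\delta_i^2+(x-x_i)^2},\qquad\text{where }\sqrt8\,\delta_i=h^2a_i .$$
Set $Z_{i0}:=\partial U_i/\partial\delta_i$ and $Z_{il}:=\partial U_i/\partial x_{i,l}$, $l=1,\dots,4$. Fix a radial cut-off function $\chi$ supported in the unit ball, and let $Y_{il}$ be the multiple of $\chi(h^{-2}(x-x_i))U_i^2Z_{il}$ for which $\int Y_{il}Z_{il}=1$. A function $U$ on $T$ is a \emph{necklace} if, for some $\bz$ and some number $\mu$,
\begin{equation}\label{eq:necklace}
-\Delta U-U^3=\mu e\qquad\text{and}\qquad\int(U+U_i)Y_{il}=0\quad\text{for all }i,l,
\end{equation}
where $e:=\sum_i\sum_{l\geq1}(x_{i+1}-x_{i-1})_l\,Y_{il}$. Note that these conditions do not involve $T$.

\begin{proposition}\label{prop:local}
Let $\gamma$ be nondegenerate. There is $\kappa>0$ such that, for $k$ large, $\|u-Q\|<\kappa$ and $\phi\in\R$, there is a necklace $U=U(u,\phi)$ with $U=u$ on $\partial T$. It is $h$-periodic in the \emph{phase} $\phi$ and has the following properties:
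\begin{itemize}
\item[(a)] With $\gamma_u$ evaluated at $\phi+ih$,
$$x_i=\gamma_u+O(h^{0.9}),\quad\frac{x_{i+1}-x_i}h=\gamma_u'+O(h^{0.4}),\quad a_i=\frac3{\pi^2}v(\gamma_u)\gamma_u'^2+O(h^{0.4}),$$
and $U=v-\sum_iU_i+O(h^{0.9})$ uniformly in $T$.
\item[(b)] The flux $\cF(u,\phi):=\partial_\nu(U-v)\,dS|_{\partial T}$ equals $6h\,(\ell^2)'(u)+O(h^{1.4})$.
\item[(c)] $\bz$, $\mu$ and $\cF$ extend holomorphically to complex $u$ and to $|\mathrm{Im}\,\phi|<\kappa$, with the same estimates. So does $U(x_i+z)$, also as a function of $z$, within distance $\kappa|z|$ of the real points $z$ which satisfy $\frac h2|\gamma'|\leq|z|\leq\kappa$ and make an angle of at least $\frac\pi4$ with $\pm\gamma'$.
\item[(d)] For real $u$, the quantities $\mu$ and $\cF(u,\phi)-\cF(u,0)$ are $O(e^{-\kappa k})$, and so are the derivatives of the latter. Moreover, $\langle e,dU\rangle$ is bounded and $\langle e,\partial_\phi U\rangle$ is bounded away from zero.
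\end{itemize}
\end{proposition}

\begin{proof}
It suffices to consider $|\phi|<\kappa$. Let $\bz^0$ be given by $x_i^0:=\gamma(ih)$ and $a_i^0:=\frac3{\pi^2}Q(x_i^0)\gamma'(ih)^2$. Let $\mathcal D$ be the set of complex configurations such that $|a_i-a_i^0|$, $|\zeta_i|$ and $|\zeta_{i+1}-\zeta_i|/h$ are less than a small constant $\kappa_0$, where $\zeta_i:=x_i-x_i^0$. We will take $\kappa$ much smaller than $\kappa_0$. Define
\begin{equation}\label{eq:E}
\cE(\bz):=\sum_ia_iv(x_i)-\frac{h^2}2\sum_{i\neq j}\frac{a_ia_j}{(x_i-x_j)^2},\qquad\beta_i:=\frac{\partial\cE}{\partial a_i},\qquad F_i:=\frac{\partial\cE}{\partial x_i}.
\end{equation}

\emph{Step 1: Complex data.} Let $B_i$ be the ball of center $x_i^0$ and radius $\frac h{10}\min|\gamma'|$. Choose a function $\zeta$, linear in $(\zeta_i)$ and supported near $\gamma$, with $\zeta=\zeta_i$ on $B_i$ and $\|\zeta\|_{C^1}\leq C\kappa_0$. We evaluate $v$, $U_i$, $Y_{il}$ and the Green function at the points $\Psi(x):=x+\zeta(x)$, $x\in T$, and we integrate with respect to $\det D\Psi\,dx$. For real data this is just a change of variables.

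For complex data everything depends holomorphically on the data, so identities which hold in the real case persist. Also $|(\Psi x-\Psi y)^2|\geq\frac12|x-y|^2$, so all kernels keep their size. In inequalities we understand that the kernel of $\cG$ is replaced by its absolute value. By the choice of $T$, we have $\cG(3|v|^2)\leq\frac12$.

Set $\varrho_i:=|x-x_i^0|$, $\varrho:=\min_i\varrho_i$, $S:=\sum_i|U_i|$ and $S_2:=\sum_i|U_i|^2$. Then $|U_i|$ is comparable to $h^2(h^2+\varrho_i)^{-2}$, $S$ is bounded outside $\bigcup B_i$, and $|Y_{il}|\leq C|U_i|^2$. Summing the bounds for single beads, we get
\begin{equation}\label{eq:potentials}
\cG(S)\leq Ch,\qquad\cG(S_2)\leq C(1+h^{-2}\varrho)^{-3/2}+Ch\leq C(S+h).
\end{equation}
Let $W:=v-\sum_i\cG(U_i^3)$, so that $W=v-\sum_iU_i+O(h)$. On $B_i$ we write $W=b-U_i$. Then
\begin{equation}\label{eq:b}
b(x_i)=\beta_i+O(h),\qquad a_i\nabla b(x_i)=F_i+O(h),\qquad|\nabla^nb|\leq C_nh^{-n}.
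\end{equation}

\emph{Step 2: Reduction to the parameters of the beads.} Assume that $\max|\beta_i|\leq h^{0.9}$. We look for $U=W+\psi$ and $c=(c_{il})$ such that
\begin{equation}\label{eq:psi}
\psi=\cG(R),\qquad R:=U^3-v^3+\sum_iU_i^3+\sum_{i,l}c_{il}Y_{il},\qquad\int(b+\psi)Y_{il}=0 .
\end{equation}
The first equation says that $-\Delta U-U^3=\sum c_{il}Y_{il}$. The linear part of \eqref{eq:psi} is the operator
$$(\psi,c)\mapsto\Big(\psi-\cG\big(3W^2\psi+\textstyle\sum c_{il}Y_{il}\big),\ h^{-4}\int\psi Y_{il}\Big)$$
on $L^\infty\times\ell^\infty$, which is Fredholm of index $0$. We claim that it has a uniformly bounded inverse. By Cauchy's estimates, it suffices to prove this for $\bz=\bz^0$ and $v=Q$, and then to decrease $\kappa_0$.

Arguing by contradiction, take $(\psi,c)$ of norm one whose images tend to $0$ as $k\to\infty$. Since $W^2\leq v^2+C(S+S_2)$, the estimates \eqref{eq:potentials} give $|\psi|\leq C(1+h^{-2}\varrho)^{-3/2}+o(1)$. So, rescaling by $h^2$ about a suitable bead, we obtain in the limit a bubble $U_*$ and a nonzero pair $(\psi_*,c_*)$ with
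$$-\Delta\psi_*-3U_*^2\psi_*=\textstyle\sum_lc_{*l}Y_l,\qquad\int\psi_*Y_l=0,\qquad|\psi_*|\leq C(1+|x|)^{-3/2}.$$
Then $\psi_*\in D^{1,2}(\R^4)$, and testing with $Z_l$ gives $c_*=0$. The kernel of $-\Delta-3U_*^2$ in $D^{1,2}(\R^4)$ is spanned by the $Z_l$ \cite{rey}, so $\psi_*=0$. This contradiction proves the claim.

For $(\psi,c)=0$ we have $|R|\leq CS+C\sum_i1_{B_i}|U_i|^2(|\beta_i|+h+\varrho_i/h)$. Also $\cG(1_{B_i}|U_i|^2\varrho_i/h)\leq C\min\{h,h^4\varrho_i^{-2}\}$, and $\cG(|W|)$ is bounded. So the contraction principle gives a unique small solution to \eqref{eq:psi}, which is holomorphic in the data and satisfies
$$\|\psi\|_\infty+\max|c_{il}|\leq C(\max|\beta_i|+h).$$
Inserting this in \eqref{eq:psi} and using \eqref{eq:potentials} again, we get $|\psi|\leq C(h+S)$. It follows that $\|R\|_{L^1}\leq Ch$.

\emph{Step 3: The multipliers.} Let $z$ be one of the functions $Z_{i0}$ or $h^{-2}Z_{il}$, $l\geq1$. Then $|z|\leq C(h^2+\varrho_i)^{-3}$ and $z-\cG(3U_i^2z)=O(1)$. As $\cG$ is symmetric,
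$$\int(R-3U_i^2\psi)z=\int R\,\big(z-\cG(3U_i^2z)\big)=O(h).$$
Outside $B_i$ the integrand on the left is bounded by $C(h+S+S_2)\varrho_i^{-3}$, whose integral is $O(h\log k)$. On $B_i$,
$$R-3U_i^2\psi=\textstyle\sum_lc_{il}Y_{il}+3U_i^2b+O\big(1+|U_i|(h^{1.8}+h^{-2}\varrho_i^2)\big),$$
and the last term contributes $O(h)$. In $\int_{B_i}3U_i^2bz$ we expand $b$ about $x_i$, to second order if $l=0$ and to third order if $l\geq1$. By parity only the term $b(x_i)$, respectively $\partial_lb(x_i)$, survives, and the remainder contributes $O(h\log k)$. Since $\int_{\R^4}U_i^3=4\pi^2h^2a_i$, we conclude from \eqref{eq:b} that
\begin{equation}\label{eq:c}
c_{i0}=-4\pi^2\sqrt8\,(\beta_i+r_i),\qquad(c_{il})_{l\geq1}=-4\pi^2h^2(F_i+r_i'),
\end{equation}
where $r_i$ and $r_i'$ are holomorphic in the data and $O(h\log k)$.

\emph{Step 4: Choice of the beads.} Let $\bz^*$ be the configuration given by the leading terms in (a). By Lemma \ref{lem:consistency}, $\beta_i$ and $F_i$ are $O(h)$ at $\bz^*$. Given $(\beta',F')$ of $\ell^\infty$-norm less than $h^{0.9}$, we solve the system
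$$\beta_i=\beta_i',\qquad F_i=F_i'+\mu'\,\frac{x_{i+1}-x_{i-1}}{2h},\qquad\sum_i(x_i-x_i^*)\cdot\gamma_u'(\phi+ih)=0$$
for $(\bz,\mu')$. By Lemma \ref{lem:hessian} and Cauchy's estimates, its linearization at $(\bz^*,0)$ has a uniformly bounded inverse in the norm \eqref{eq:norm}. The sup norm which defines $\mathcal D$ is at most $Ch^{-1/2}$ times that norm. So the linearization changes little in a ball of radius $\kappa h^{1/2}$. Hence there is a unique solution in this ball, it is holomorphic, and its distance from $(\bz^*,0)$ is $O(h+\|(\beta',F')\|_\infty)$.

The map $(\beta',F')\mapsto-(r,r')$ is holomorphic from the ball of radius $h^{0.9}$ to the ball of radius $Ch\log k$. So it is a contraction in the smaller ball and has a unique fixed point. By \eqref{eq:c}, this yields a necklace which satisfies (a). Periodicity follows from uniqueness, by relabeling the beads.

\emph{Step 5: The remaining assertions.} By (a), the function $w:=U-v$ satisfies
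$$(-\Delta-3v^2)w=3vw^2+w^3+\mu e=-\textstyle\sum_iU_i^3+\text{error},$$
where the error is $O(h^{1.8})$ in $L^1(T)$, and pointwise near $\partial T$. So, for every solution $\dot v$ to $-\Delta\dot v=3v^2\dot v$ with $\|\dot v\|_{L^1(\partial T)}\leq1$,
$$\int_{\partial T}\dot v\,\partial_\nu w=4\pi^2h^2\sum_ia_i\dot v(x_i)+O(h^{1.8})=12h\,\ell^2\int_0^1\frac{\dot v}v(\gamma_u)\,ds+O(h^{1.4}).$$
The variation of $\ell$ is $\ell\int_0^1\dot v/v$. This proves (b).

In Step 1 we may add to $\zeta$ any $C^1$-small complex function which is supported near $\gamma$ and vanishes on $\bigcup B_i$. The construction depends holomorphically on this function, and for real data it only reparametrizes $T$. Using a vector times a cut-off function at scale $|z|$ about $x_i^0+z$, we obtain the extension in (c).

Differentiating the constraints in \eqref{eq:necklace} gives
$$\langle e,dU\rangle=-\sum_i(x_{i+1}-x_{i-1})\cdot dx_i+O(h^2).$$
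So the last claim in (d) follows from (a) and (c). A bounded holomorphic $h$-periodic function in a strip of fixed width differs from its mean by $O(e^{-\kappa k})$ in a smaller strip. This applies to $\cF$ and to $\mu$. Finally, for real $u$, the multiplier $\mu$ vanishes at a phase where the energy of $U$ is minimal. This proves (d).
\end{proof}

\subsection{Adding necklaces to a family}

If $u=v[u]$ in $T$ and we extend $U$ by $u$ outside $T$, then
\begin{equation}\label{eq:glue}
J'(U)=J'(u)+\cF(u,\phi)+\mu e .
\end{equation}
We call $u$ the \emph{outer part} of $U$.

\begin{proposition}\label{prop:family}
Let $(u_p)$ be a family and $\cK\subset P$ a compact set of critical points of $f$. For $p$ near $\cK$, let $\gamma_1,\dots,\gamma_n$ be disjoint nondegenerate simple closed geodesics of $u_p^2dx^2$, of lengths $\ell_j$, which depend smoothly on $p$ and miss the supports of the sources. Then there is a neighborhood $P'$ of $\cK$ and, for all large $k_1,\dots,k_n$, a family $(U_{p,\phi})$ on $P'\times\R^n$ which has a necklace of $k_j$ beads along $\gamma_j$. It is $h_j$-periodic in $\phi_j$, its sources are $E_p$ and the functions $e$ of the necklaces, and $U_{p,\phi}-u_p\in N_p$. As $h:=\max h_j\to0$:
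\begin{itemize}
\item[(a)] $U_{p,\phi}\to u_p$ away from the geodesics and the sources, and the centers of the beads satisfy $x_i-\gamma_j(\phi_j+ih_j)\to0$. The convergence holds for all derivatives, including those in $(p,\phi)$.
\item[(b)] $d[J(U_{p,\phi})]=d\big[f+6\sum_jh_j\ell_j^2\big]+O(h^{1.4})$.
\end{itemize}
\end{proposition}

\begin{proof}
Near a point of $\cK$ we fix thin tubes $T_j$ and take as outer part the function $\tilde u_p$ which corresponds to $\cR=\sum_j\cF_j(\cdot,\phi_j)$. Then \eqref{eq:glue} gives (F1), and Proposition \ref{prop:local}(d) gives (F2). Each equation we have solved has an invertible linearization. So, at a solution, every $\dot U$ for which $J''(U)\dot U$ is a source is tangent to the family. Together with (F2), this gives (F3). Statements (a) and (b) follow from Proposition \ref{prop:local}, elliptic estimates and \eqref{eq:Theta}.

These local families fit together. Indeed, when $T_j$ is replaced by a thinner tube, the conditions \eqref{eq:necklace} do not change, and $v$, $\beta_i$ and $F_i$ change by $O(h_j)$. So we remain within the uniqueness ranges of Steps 2 and 4. A global phase is defined by $\sum_i(x_i-\gamma_j(\phi_j+ih_j))\cdot\gamma_j'(\phi_j+ih_j)=0$. It differs from the local ones by $o(1)$, with all derivatives.
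\end{proof}

We record a consequence of uniqueness.
\begin{itemize}
\item[$(U)$] Suppose that two families pass through the same solution $Q$, and that we add necklaces to both along the same geodesics. Then a solution in one of the new families, whose outer part is close to $Q$, belongs also to the other one.
\end{itemize}
Indeed, its outer part $u$ satisfies $J'(u)+\sum\cF_j=0$, and in either family it lies in $u_p+N_p$ for some $p$.

Next we turn to symmetric families.

\begin{proposition}\label{prop:minimizing}
Let $(u_p)$ be a minimizing family in $\X^G$ and let $\cK$ be its set of minimizers. On an open set $O\subset P$, let $\gamma_1,\dots,\gamma_n$ be a $G$-invariant collection of geodesics as above. Instead of nondegeneracy, assume that the stabilizer of each $\gamma_j$ acts faithfully on $\gamma_j$, and that the Jacobi fields which it leaves invariant are multiples of $\gamma_j'$. Let $t_j>0$ be invariant weights, and assume that the minimizers of $\sum t_j\ell_j^2$ on $\cK\cap O$ form a nonempty compact set $\cK'$.

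Let the $k_j$ be invariant multiples of $|G|$, with $h_j=\eps(t_j+o(1))$ as $\eps\to0$. Then:
\begin{itemize}
\item[(a)] Proposition \ref{prop:family} holds in $\X^G$ near $\cK'$. There is one phase for each orbit of geodesics, except for the geodesics which are reversed by an element of $G$. These have none.
\item[(b)] After restricting $p$ to a suitable open set, the new family is minimizing. Its minimizers form a compact set modulo the periods, and their $p$-components tend to $\cK'$.
\item[(c)] At these minimizers, $\dim\ker J''(U)\leq8n+\max_{\cK'}\dim\ker J''(u_p)$, the kernels being taken in the whole of $\X$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We place the beads so that the fixed points of the reversing elements lie halfway between two of them. Then $G$ acts freely on the beads. We define $U_i$, $Y_{il}$ and $\Psi$ as before at one bead in each orbit, and transport them to the other beads. The equation, the operator $\cG$ and the energy $\cE$ of the point charges $h^2a_i$ are conformally covariant. So the estimates at a transported bead can be read in the transported coordinates. Step 4 is now carried out among symmetric configurations, using the last assertion of Lemma \ref{lem:hessian}. The resulting necklace is symmetric, by uniqueness.

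(b) Take a small compact neighborhood of $\cK'$ with smooth boundary, and let $D$ be one of its components which meets $\cK'$. Over $D$ the new energy is $f+6\eps\sum t_j\ell_j^2+o(\eps)$, up to a constant. Hence its minimizers tend to $\cK'$, and they lie over the interior of $D$.

(c) Along a subsequence, the outer parts converge to some $u_p$ with $p\in\cK'$. Fix one of the necklaces. The limit geodesic has at most $8$ independent periodic Jacobi fields. We repeat Step 4 without symmetry, starting from the given necklace, with one multiplier and one linear constraint on $\bz$ for each of these fields. This works for all complex $u$ within distance $h^{0.95}$ of the given outer part. The flux is $O(h)$ in this ball, so its derivative at the center is $O(h^{0.05})$.

Let $\dot U\in\ker J''(U)$ satisfy the linearized constraints for all necklaces. In each tube it is then tangent to the necklaces just constructed. Therefore its outer part $\dot u$ determines it, and satisfies $J''(u_p)\dot u=o(\|\dot u\|)$. If, in addition, $\dot u$ is orthogonal to $\ker J''(u_p)$, it vanishes. This proves the bound.
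\end{proof}

When we add necklaces to a nonsymmetric family along an orbit of geodesics with trivial stabilizers, we also use the transported definitions. Then $(U)$ applies to a symmetric and a nonsymmetric family as well.

\section{Reflection of geodesics}\label{sec:reflection}

Write $z=(z_0,z')\in\R\times\R^3$, $r:=|z'|$ and $e_0:=(1,0)$. By Proposition \ref{prop:local}, in a frame where $\gamma'$ points along $e_0$, the function $U(x_i+h|\gamma'|z)/v(x_i)$ converges to
$$V(z):=1-\frac3{\pi^2}\sum_{j\in\Z}\frac1{|z-je_0|^2}=1-\frac{3\sinh2\pi r}{\pi r(\cosh2\pi r-\cos2\pi z_0)}.$$

\begin{lemma}\label{lem:model}
Let $\omega_\pm$ be unit vectors orthogonal to $e_0$, with $\omega_+\neq\pm\omega_-$. The metric $V^2dz^2$ has a simple geodesic in $\{z_0=0,\,V>0\}$ whose ends go to infinity in the directions $\omega_\pm$. The map which assigns to a nearby geodesic its two asymptotic directions is a local diffeomorphism into $\Sp^3\times\Sp^3$.
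\end{lemma}

\begin{proof}
The geodesics are the trajectories of $\ddot z=V\nabla V$ with $|\dot z|=V$. As $\nabla^nV=O(r^{-n-1})$, the asymptotic directions depend smoothly on them. In the invariant hyperplane $z_0=0$ the force is central, with $V=1-3s^{-1}\coth s$, where $s=\pi r$. Put $\rho:=rV$. For angular momentum $b>0$, the angle between the two ends is
$$2\int_{\rho>b}\frac{b\,dr}{r\sqrt{\rho^2-b^2}}=2\int_0^{\pi/2}\sigma\Big(\frac b{\cos\theta}\Big)d\theta,\qquad\sigma(\rho):=\frac{d\log r}{d\log\rho}=\frac{1-3s^{-1}\coth s}{1+3\sinh^{-2}s}.$$
The function $\sigma$ increases from $0$ to $1$ and has a positive derivative. So the angle is a diffeomorphism from $(0,\infty)$ onto $(0,\pi)$. This proves existence, and nondegeneracy within the hyperplane.

A variation $\xi$ of $z_0$ satisfies $\ddot\xi=V(\partial_0^2V)\,\xi$, and $\partial_0^2V>0$ at $z_0=0$. So $|\xi|$ is convex, and $\dot\xi$ tends to zero at both ends only if $\xi=0$.
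\end{proof}

Note that the two angles with the necklace need not be equal, because the necklace is corrugated. We call a pair of directions \emph{admissible} if it lies in a fixed neighborhood of the pairs in Lemma \ref{lem:model}. This neighborhood is taken so small that the geodesic continues smoothly, remains simple and nondegenerate, and stays in $\{V>0,\ |z|>\frac12,\ |z_0|<\frac r2\}$.

\begin{proposition}\label{prop:reflection}
In the situation of Proposition \ref{prop:family} or \ref{prop:minimizing}, let $\Gamma$ be a simple closed geodesic polygon of $u_p^2dx^2$, which depends smoothly on $(p,\phi)$ near a compact set. Assume that its vertices are points $\gamma_j(\phi_j+\alpha)$ with constant $\alpha$, at which the edges leave in admissible directions. Assume also that its edges have no conjugate points, miss the sources, and meet the $\gamma_j$ only at the vertices.

Then, for large $k_j$, the metric $U_{p,\phi}^2dx^2$ has a nondegenerate simple closed geodesic which misses the sources and converges to $\Gamma$. Its length, and its parametrization away from the vertices, converge with all derivatives in $(p,\phi)$.
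\end{proposition}

\begin{proof}
Fix a vertex $c$, with edge directions $\omega_\pm$, and let $x_i$ be the bead with $i=\lfloor\alpha k_j\rfloor$. Write $h=h_j$. Take $R$ large and $r_0$ small. Let $x_\pm$ vary in small complex neighborhoods of the points of the two edges at distance $r_0$ from $c$. The data $(u,\phi)$ of the necklace also vary in a small complex neighborhood.

We write a curve which ends at $x_\pm$ as $x_i+t\omega_\pm+\eta(t)$, with $\eta\perp\omega_\pm$ and $t\geq Rh$. The geodesic equation is $\eta''=\mathsf A(\eta')\nabla\log U$, with $\mathsf A$ a polynomial. By Proposition \ref{prop:local}(c), in a complex cone about $\omega_\pm$,
$$|\nabla\log U|\leq C(1+ht^{-2}+h^{0.9}t^{-1}).$$
The integral of the right-hand side is $O(r_0+R^{-1})+o(1)$. So a contraction argument for $\eta'$ in the sup norm gives a unique geodesic of small slope which ends at $x_\pm$ and has a prescribed value $\eta(Rh)$, small compared to $Rh$. It is holomorphic in all data. As $h\to0$, it converges to the geodesic of $v^2dx^2$ from $c$ to $x_\pm$. By the same integral bound, its rescaling by $h^{-1}$ converges to the half-geodesic of the model which starts at the prescribed point and whose asymptotic direction is the direction of that geodesic at $c$.

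We join these two arcs by a geodesic in the region $|x-x_i|\leq CRh$. This amounts to six equations, matching the slopes at both ends, on the six dimensional space of such geodesics. The equations are holomorphic, and after rescaling they converge to those of Lemma \ref{lem:model}. Hence they have a nondegenerate solution. So there is a geodesic from $x_-$ to $x_+$ which depends holomorphically on all data. In particular, its endpoints are not conjugate. Its length converges, with all derivatives, to $\mathrm{dist}(x_-,c)+\mathrm{dist}(c,x_+)$.

Finally, we let the points $x_\pm$ of all vertices vary on hypersurfaces transversal to the edges. The limit of the total length has a nondegenerate critical point, because the edges have no conjugate points. This critical point persists, and yields the closed geodesic.
\end{proof}

\section{A symmetric solution with seven parallel necklaces}\label{sec:symmetric}

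Fix $M\geq2$ and identify $\R^4$ with $\C^2$. Setting $u=|z|^{-1}w$ and $t=\log|z|$, the equation becomes $-\Delta w+w=w^3$ on $\R\times\Sp^3$. Functions which are invariant under the Hopf action $z\mapsto\mathrm e^{\mathrm i\tau}z$ live on $\R\times\Sp^2$, where the cubic nonlinearity is subcritical. Let $\xi=\arg(z_1\bar z_2)$ be the longitude and $\theta$ the latitude on $\Sp^2$. Set $\Lambda:=\{|\xi|<\frac\pi{2M}\}\subset\R\times\Sp^2$, and let $y\in\R^3$ be normal coordinates at the point $\theta=\xi=t=0$, along these three directions.

By concentration compactness, the Dirichlet problem in $\Lambda$ has positive least energy solutions. Those for which $t=0$ bisects $\int w^4$ form a compact set $\cK_0$.

\begin{lemma}\label{lem:lune}
Every $w\in\cK_0$ is even in $\theta$, $\xi$ and $t$, and $\partial_\xi w<0$ for $\xi>0$. Moreover,
$$w=w_0\Big(1-\frac12\sum_jH_jy_j^2+O(|y|^4)\Big),\qquad H_j>0,\qquad\sum_jH_j=w_0^2-1 .$$
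\end{lemma}

\begin{proof}
We use polarization, as in \cite{bww}. Consider a mirror of $\R\times\Sp^2$ which is orthogonal to one of the three coordinate axes at a point of $\Lambda$. It reflects one side of $\Lambda$ into the other side. So the polarization of $w$ is again a least energy solution, and $|w-w^*|$ solves a linear equation in the reflected part, where $w^*$ is the reflection of $w$. By the strong maximum principle, $w-w^*$ either vanishes or has a strict sign there.

If the mirror misses the origin, then $w$ is larger on the side of the origin. For $\theta$ and $\xi$ this follows from the boundary condition, and for $t$ from the normalization. Letting the mirror tend to the origin from both sides, we see that $w$ is even. Let $X_j$ be the Killing field which moves the mirrors along the $j$-th axis. By Hopf's lemma, $X_jw<0$ on the positive side of the central mirror. As $X_jw$ solves the linearized equation and vanishes on that mirror, Hopf's lemma gives $H_j>0$. The last identity is the equation at the origin.
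\end{proof}

By odd reflection, we regard the elements of $\cK_0$ as solutions in $\X$. For a large multiple $n$ of $2M$, let $G$ be the finite group generated by
$$g_0(z)=(z_1,\mathrm e^{\mathrm i\pi/M}z_2),\qquad g_1(z)=\mathrm e^{\mathrm i\pi/n}(z_2,z_1),\qquad g_2(z)=\bar z/|z|^2,$$
with the character $g_0\mapsto-1$, $g_1\mapsto1$, $g_2\mapsto1$. Then $\cK_0\subset\X^G$. Because of $g_0$,
\begin{equation}\label{eq:vanishing}
\text{every solution in }\X^G\text{ vanishes to order at least }M\text{ at }x_*:=(1,0).
\end{equation}
Let $\gamma_0$ be the Hopf orbit over $y=0$. Its stabilizer is generated by $g_1$ and $g_2$, and it acts faithfully on $\gamma_0$, by $\tau\mapsto\pm\tau+\pi j/n$. On the variable $y$ it acts by the half-turns about the three axes. The half-turns about the first two axes reverse the orbits.

\begin{lemma}\label{lem:base}
If $n$ is large, $\cK_0$ is the set of minimizers of a minimizing family in $\X^G$. The members of this family are Hopf invariant and even in $\theta,\xi,t$, and its sources vanish near $G\gamma_0$.
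\end{lemma}

\begin{proof}
The space $\X^G$ splits into three parts: the functions with zero Hopf average, the Hopf invariant functions which are odd in each of $\theta,\xi,t$, and those which are even in each of them. Let $Q\in\cK_0$. On the first part $J''(Q)$ is positive if $n^2>3\max w^2$. The functions in the second part vanish for $\xi\in\frac\pi M\Z$. Between two such meridians $\partial_\xi w$ is a zero mode of one sign, so it is the first eigenfunction. Since it is even in $t$, $J''(Q)$ is positive on the second part. The functions in the third part vanish on $\partial\Lambda$.

The form $J''(Q)$ is also positive on the functions supported in a thin neighborhood of $G\gamma_0$. So, by compactness, there is a finite dimensional space $E$ of smooth functions in the third part, vanishing near $G\gamma_0$, such that $J''(Q)$ is positive on the annihilator $N$ of $E$ for all $Q\in\cK_0$. As $J''(Q)(Q,Q)<0$, it is nondegenerate on $\R Q\oplus N$.

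Hence the functions $u$ near $\cK_0$ such that $J'(u)=0$ on $\R u\oplus N$ form a family, with sources $\{e\in E:\langle e,u\rangle=0\}$. By uniqueness, this family lies in the third part. It is contained in the Nehari manifold, so its minimizers are $\cK_0$.
\end{proof}

In $\R\times\R^3$ we call the first coordinate the \emph{height}. Given mutually orthogonal nonzero vectors $A,B,C\in\R^3$, let $\mathcal L$ be the union of the seven vertical lines through $0,\pm A,\pm B,\pm C$. By a \emph{rhombus} we mean a horizontal rhombus with vertices over $\pm A,\pm B$, or over $\pm A,\pm C$.

\begin{proposition}\label{prop:seven}
There are $n$, $A$, $B$, $C$ and a number $d_0$, which depend only on $M$, with the following property. Given $\vartheta>0$ and finitely many rhombi of both types at distinct heights, there is a minimizing family in $\X^G$. On an open subset $O$ of it there are disjoint nondegenerate simple closed geodesics, called \emph{roots}, one for each rhombus, which miss the sources. Moreover:
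\begin{itemize}
\item[(a)] Among the minimizers of the family in $O$, those which minimize the sum of the squared lengths of the roots form a nonempty compact set $\cK_1$.
\item[(b)] $\dim\ker J''(u_p)\leq d_0$ for $p\in\cK_1$.
\item[(c)] After a similarity of $\R^4$, the ball $\{|x|\leq1/\vartheta\}$ is disjoint from its $G$-images. In this ball, at distance at least $\vartheta$ from $\mathcal L$, there are no sources and, for $p\in\cK_1$, a constant multiple of $u_p^2dx^2$ is $\vartheta$-close in $C^4$ to the Euclidean metric. The roots are $\vartheta$-close to the rhombi, as parametrized curves.
\end{itemize}
\end{proposition}

\begin{proof}
For the family of Lemma \ref{lem:base}, $\gamma_0$ is a closed geodesic. If $n$ is large it has no nonzero invariant Jacobi field. We add necklaces of $k_0$ beads along $G\gamma_0$, by Proposition \ref{prop:minimizing}. Put $r:=(6/k_0)^{1/3}$ and $y=r\eta$. Summing the beads, Proposition \ref{prop:local}(a) shows that the new functions, written on the cylinder, are
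$$w_0\big(1-r^2\,\mathsf V(\eta)+o(r^2)\big),\qquad\mathsf V(\eta):=\frac12\sum_jH_j\eta_j^2+\frac1{|\eta|}.$$
This holds locally uniformly in $\eta\neq0$, with all derivatives in $\eta$. So the length of a curve $\eta(\tau)$ is
$$w_0\int_0^{2\pi}\Big(1+r^2\big(\tfrac12|\eta'|^2+\langle\mathsf B\eta,\eta'\rangle-\mathsf V(\eta)\big)+o(r^2)\Big)d\tau,$$
where the constant skew matrix $\mathsf B$ comes from the Hopf connection.

The six constants $\pm H_j^{-1/3}e_j$ are critical points of the leading term. They are nondegenerate among the curves with the same symmetries. Indeed, the nonconstant Fourier modes have frequency at least $n$, which we take large, and the invariant constant modes point along $e_j$, where $\partial_j^2\mathsf V=3H_j$. So we obtain six closed geodesics, of lengths
\begin{equation}\label{eq:satellites}
\ell_j=2\pi w_0\big(1-\tfrac32r^2H_j^{1/3}+o(r^2)\big),\qquad j=1,2,3 .
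\end{equation}

The values of $(\ell_1^2,\ell_2^2,\ell_3^2)$ at the minimizers of the present family form a compact set. For almost every choice of positive weights, $\sum t_j\ell_j^2$ attains its minimum at only one point of this set. Then each $\ell_j$ is constant on the corresponding set $\cK'$. By \eqref{eq:satellites}, the oscillations of $w_0$ and of $H_i^{1/3}-H_j^{1/3}$ on $\cK'$ tend to zero as $k_0\to\infty$. Since $\sum H_j=w_0^2-1+o(1)$, so does the oscillation of each $H_j$. Hence, along a subsequence, the vectors $H_j^{-1/3}e_j$ converge uniformly on $\cK'$. We call their limits $A,B,C$.

With $k_0$ large and fixed, we add necklaces with these weights along the six geodesics and their images. Two applications of Proposition \ref{prop:minimizing}(c) give a bound $d_0$ which does not depend on the numbers of beads.

Now dilate by $1/r$ about a point of $\gamma_0$ with trivial stabilizer. The seven necklaces are then close to $\mathcal L$, and the metric is close to a Euclidean one away from them. Proposition \ref{prop:reflection} turns the rhombi into closed geodesics. The family has one phase, which slides the beads over $C$ and $-C$ in opposite directions. Let $O$ be the set where this displacement, in the dilated coordinates, is less than a small constant. Up to small errors, the sum of the squared lengths of the roots is a strictly convex function of the displacement, with minimum at $0$. The set of minimizers of the family is periodic in the phase, with arbitrarily small period. Hence $\cK_1$ is compact, and the displacement is as small as we please on it. This proves (a) and (c).
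\end{proof}

\section{A web of closed geodesics}\label{sec:web}

Fix $m\geq1$ and $L\geq1$, and take $M=m+1$ in the previous section. Let $\mathcal H_m$ be the space of harmonic polynomials of degree at most $m$. Set $d_1:=d_0+\dim\mathcal H_m$.

\subsection{The Euclidean design}

Let $P_1$, $P_2$ and $P_3$ be the feet of the perpendiculars from $0$ to the segments $[A,B]$, $[-A,C]$ and $[P_1,P_2]$. They are interior points of these segments; for $P_3$ this is because $P_1\cdot P_2<0$. A \emph{tree} consists of the following quadrilaterals, where $z\in\{0,5\}$.
\begin{itemize}
\item Generation 1: the rhombi over $\pm A,\pm B$ at heights $z\pm1$, and those over $\pm A,\pm C$ at heights $z\pm2$.
\item Generation 2: the boundaries of $[z-1,z+1]\times[-P_1,P_1]$ and of $[z-2,z+2]\times[-P_2,P_2]$.
\item Generation 3: the parallelograms at height $z$ with vertices over $\pm P_1,\pm P_2$.
\item Generation 4: the boundary of $[0,5]\times[-P_3,P_3]$.
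\end{itemize}
The polygons of the first three generations are called \emph{carriers}. Each polygon of generation 2, 3 or 4 has two \emph{parents} in the previous generation. It has one vertex on each of two opposite sides of each parent. These four sides are parallel, and the polygon is orthogonal to them. To \emph{slide} the polygon means to translate it along them.

This design can be deformed. Suppose that we are given a metric which is nearly Euclidean away from $\mathcal L$, closed geodesics close to the rhombi, and a small phase $\phi_\Gamma$ for each carrier $\Gamma$. We parametrize each carrier by $\R/\Z$ with constant speed, starting from a fixed transversal to one of its edges. One generation after another, we put each vertex at a point $\Gamma(\phi_\Gamma+\alpha)$ of its carrier, and join the vertices by short geodesics. The number $\alpha$ is the \emph{attachment} of the vertex.

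If the vertices of a polygon of the tree, with edges of lengths $l_i$, are displaced by $\sigma_i$ along the four parallel sides, its length becomes
\begin{equation}\label{eq:tilt}
\ell(\sigma)=\sum_{i\in\Z/4\Z}\sqrt{l_i^2+(\sigma_{i+1}-\sigma_i)^2}.
\end{equation}
The phase of a parent moves two vertices in opposite directions. So the length has a nondegenerate minimum as a function of the phases of the two parents, and this persists under small deformations. The phases at which all these minima are attained are called \emph{balanced}.

A \emph{cell} consists of four disjoint vertical translates of a tree, together with a further quadrilateral, its \emph{main probe}, which has one vertex on a parallelogram of each of the four trees. A \emph{phase probe} is a quadrilateral close to one of generation 2, 3 or 4, and attached to the same sides.

\begin{lemma}\label{lem:design}
There is an arrangement of $L(3d_1+1)$ cells and finitely many phase probes with the following properties, for the Euclidean metric and balanced phases:
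\begin{itemize}
\item[(a)] All polygons are simple. Their vertices are distinct and admissible, they meet each other only where one is attached to another, and only the rhombi meet $\mathcal L$.
\item[(b)] Each pair of parents has $L$ disjoint sets of phase probes. For each set, regarding the lengths $\ell_j$ as functions of the two phases, the equations
$$\partial_a^2(\ell_j^2)+\partial_b(\ell_j^2)=0\quad\text{for all }j$$
have no solution $(a,b)\in\C^2\times\C^2$ other than $(0,0)$.
\item[(c)] For each tree there is a four-parameter variation of the attachments on its carriers, such that the vertex of the main probe on this tree is a local diffeomorphism of the parameters.
\end{itemize}
These properties are stable under small deformations.
\end{lemma}

\begin{proof}
We begin with (b). Let $a,b\in\C^2$, and denote also by $a,b$ the corresponding directions in $\sigma$-space. Suppose that $(\partial_a^2+\partial_b)\ell^2=0$ for all $\sigma$ near $0$. Since $\ell$ is even, both terms vanish identically. The Hessian at $0$ then shows that $b=0$. Also, $\ell^2$ is affine along every complex line in the direction $a$. If $a\neq0$, some difference $\sigma_{i+1}-\sigma_i$ varies along these lines, and by \eqref{eq:tilt} the function $\ell^2$ has a branch point on a generic one. So $a=0$. The equations are linear in five monomials. Hence five values of $\sigma$, which may be taken arbitrarily small, suffice. The corresponding probes may be slid freely.

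For (c), let the main probe have vertices $(z_1,P_3)$, $(z_2,-P_3)$, $(z_3,-P_3)$ and $(z_4,P_3)$, where $z_1<\dots<z_4$ are the heights of four parallelograms, one in each tree. The parameters are the slides of the two parents of the parallelogram, its own slide, and the attachment of the vertex. Modulo the last direction, they move the vertex in the directions $B-A$, $C+A$, $e_0$ and $P_2-P_1$. These are independent, because the lines through $A,B$ and through $-A,C$ are skew.

It remains to arrange (a). In a tree, the only unwanted intersections are those of the horizontal edges of generations 2 and 4 with the central line. We slide the polygon of generation 4 slightly off that line, and place its phase probes at other small nonzero slides. We place the phase probes of generation 3 slightly below height $0$ and slightly above height $5$. Then we slide the polygons of generation 2 and their phase probes by distinct, much smaller, nonzero amounts, and let the later generations follow. These probes miss generation 3, whose edges leave the vertical hyperplanes through the rhombi.

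Finally, consider an edge $[x,x']$ of a main probe. By (c), a generic small variation of the tree of $x'$ makes this edge miss $\mathcal L$ and the polygons of all other trees, except at $x$. Indeed, the cone over these curves with vertex $x$ has dimension two. Varying the tree of $x$, we make it miss the tree of $x'$ too, except at $x'$. We do this for one edge after another.
\end{proof}

We apply Proposition \ref{prop:seven} to the rhombi of this arrangement, with $\vartheta$ small, and we add the $G$-images of all polygons. We define $L$ disjoint $G$-invariant sets $\cP_1,\dots,\cP_L$ of probes. Each one contains the main probes of $3d_1+1$ cells, and one set of phase probes for every pair of parents in the whole arrangement. The polygons of generation 4 are included in $\cP_1$.

\subsection{Lengths detect deformations}

Let $B_*$ be a small ball centered at $x_*$ and let $B'$ be another ball. Their closures are disjoint, and far from $G\gamma_0$. For $u$ close to a solution in $\cK_1$, solve the equation in $B_*$ with the boundary values of $u$. Let $\bj(u)\in\mathcal H_m$ be the harmonic part of the Taylor polynomial of degree $m$ of this solution at $x_*$. Then $\bj$ is analytic and $\bj'(u)$ is supported on $\partial B_*$. As $B_*$ is small, $\bj'(u)$ is surjective.

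Let $Q=u_p$ with $p\in\cK_1$. The map $X\mapsto\delta_XQ$ is injective. Indeed, if $\delta_XQ=0$, then $X$ generates isometries of $Q^2dx^2$, so it is tangent to the roots, which are nondegenerate. A field in $\mathfrak g$ which is tangent to the rhombi vanishes at their vertices. These do not lie in a hyperplane, so the field is zero. By compactness, the same conclusion holds for the roots if $\vartheta$ is small.

Extend a basis of $\{\delta_XQ\}$ to a basis of $\ker J''(Q)$. By unique continuation, it has a dual system $e_1,e_2,\ldots\in C_c^\infty(B')$. The equations
$$J'(u)+\lambda\cdot\bj'(u)\in\mathrm{span}\{e_i\},\qquad\langle e_i,u-Q\rangle=p_i,$$
define an analytic family $u_y$, $y=(p,\lambda)$, with at most $d_1$ parameters and no symmetry. We call it a \emph{chart}. It contains all solutions close to $Q$, and the roots continue analytically to it. A \emph{slice} is a set on which $p_1,\dots,p_{15}$ are constant.

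\begin{lemma}\label{lem:chart}
If the chart is small, the following holds at each of its points. If $\dot y$ is tangent to the slice, $\dot u$ is the corresponding variation of $u_y$, $X\in\mathfrak g$, and $\dot u+\delta_Xu_y=0$ in some open set outside $B_*\cup B'$, then $\dot y=0$ and $X=0$.
\end{lemma}

\begin{proof}
By analyticity, $\psi:=\dot u+\delta_Xu_y$ vanishes everywhere outside $B_*\cup B'$. Injectivity is an open condition, so we may assume that $y=0$. Then $J''(Q)\psi+\dot\lambda\cdot\bj'(Q)$ is a source. In $B_*$ the function $\psi$ solves the linearized equation with zero boundary values, so it vanishes there. This gives $\dot\lambda=0$. Pairing with $\ker J''(Q)$ shows that the source is zero. So $\psi=0$, by unique continuation. Pairing with $e_1,\dots,e_{15}$ gives $X=0$, and then $\dot y=0$.
\end{proof}

We cover $\cK_1$ by finitely many such charts. In each of them the length of a probe is an analytic function $\ell_j(y,\phi)$ of $y$ and of the phases of all carriers. We say that a set of functions $\ell_j$ \emph{detects} a manifold at a point if every curve through that point, along which
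\begin{equation}\label{eq:detect}
\frac{d^2}{dt^2}\Big|_{t=0}\ell_j^2=0\qquad\text{for all }j,
\end{equation}
has zero velocity and zero acceleration. This property is stable under $C^2$-small perturbations, as one sees by normalizing $|\text{velocity}|^2+|\text{acceleration}|=1$.

\begin{lemma}\label{lem:detect}
For a generic choice of the parameters in Lemma \ref{lem:design}(c), the following holds in each chart. For each $l$, the lengths of the probes in $\cP_l$ detect the product of the slice and the space of phases, at every point $(y,\phi)$ with balanced $\phi$.
\end{lemma}

\begin{proof}
Fix $l$. We denote derivatives along the curve at $t=0$ by dots.

\emph{Step 1: The phases.} Fix $(y,\dot y,\ddot y)$ and a tree. Suppose that the derivatives of the phases of the earlier generations are known. For a pair of parents, the equations \eqref{eq:detect} of its phase probes read
$$\partial_{\dot\phi}^2(\ell_j^2)+\partial_{\ddot\phi}(\ell_j^2)=\text{an affine function of }\dot\phi .$$
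By Lemma \ref{lem:design}(b), their complex solutions form a bounded algebraic set, hence a finite one. By induction, there are only finitely many possibilities for the derivatives of all phases in the tree. If $\dot y=\ddot y=0$, they all vanish. So it remains to exclude $(\dot y,\ddot y)\neq0$.

\emph{Step 2: One edge.} Let $\dot u$ be a variation of $u=u_y$ which is tangent to the slice. Let $x,x'$ range over small balls about the ends of an edge of a main probe, and let them move with velocities $\sigma(x)$ and $\sigma'(x')$, which are smooth vector fields. Let $D(x,x')$ be the distance. We claim that, if
\begin{equation}\label{eq:edge}
\dot D(x,x')-cD(x,x')=F(x)+F'(x')
\end{equation}
for a constant $c$ and some functions $F,F'$, then $c=0$, $\dot y=0$ and $\sigma=\sigma'=0$.

Indeed, $\dot D=\int\dot u/u\,ds+\langle\sigma',\tau\rangle-\langle\sigma,\tau\rangle$, where $\tau$ is the unit tangent of the geodesic from $x$ to $x'$. Differentiating \eqref{eq:edge} in $x'$ along this geodesic, we get
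$$\dot u/u+\langle\nabla_\tau\sigma',\tau\rangle-c=dF'(\tau)\qquad\text{at }x'.$$
This holds for an open set of unit vectors $\tau$, hence for all of them. The left-hand side is even in $\tau$ and the right-hand side is odd, so both vanish. Therefore $\sigma'$ is a conformal Killing field. By Liouville's theorem it is some $X\in\mathfrak g$, and $\dot u+\delta_Xu=cu$. Since $\dot u+\delta_Xu$ solves the linearized equation and $u$ does not, $c=0$. Lemma \ref{lem:chart} gives $\dot y=0$ and $\sigma'=0$. By symmetry, $\sigma=0$.

\emph{Step 3: One cell.} All sets which appear below are definable in the o-minimal structure $\R_{\mathrm{an}}$. We use that such a set is a finite union of analytic cells, and that its dimension is at most the dimension of a projection plus the largest dimension of the fibers \cite{dm}.

Fix $(y,\dot y,\ddot y)$ with $(\dot y,\ddot y)\neq0$, and a cell. We claim that the parameters $(\alpha_1,\dots,\alpha_4)\in(\R^4)^4$ for which the equations \eqref{eq:detect} of this cell can be satisfied form a set of dimension at most $15$.

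Otherwise this set has interior points. By Step 1, outside a nowhere dense set, the derivatives of the phases in the $i$-th tree lie on finitely many analytic branches, which depend on $\alpha_i$ only. So, for one choice of branches, the length $\ell$ of the main probe satisfies
\begin{equation}\label{eq:mainprobe}
\ddot\ell+\dot\ell^2/\ell=0
\end{equation}
on a product of four balls. By Lemma \ref{lem:design}(c), we may use the vertices $x_1,\dots,x_4$ as coordinates. The velocity and the acceleration of $x_i$ are functions of $x_i$ alone. Hence each of $\ell$, $\dot\ell$ and $\ddot\ell$ is a sum of functions of two adjacent vertices.

Set $c:=\dot\ell/\ell$. If $\partial$ and $\partial'$ are derivatives with respect to two opposite vertices, then \eqref{eq:mainprobe} yields
$$0=\partial\partial'(\dot\ell^2/\ell)=2\ell\,\partial c\,\partial'c .$$
By analyticity, $c$ is independent of one vertex in each opposite pair. So it is independent of two adjacent vertices. Fixing the other two, the identity $\dot\ell=c\ell$ takes the form \eqref{eq:edge}. Step 2 gives $c\equiv0$, that is, $\dot\ell\equiv0$. Now Step 2 applies to every edge, and shows that $\dot y$ and the velocities of all vertices vanish. Then $\ddot\ell$ is the first variation of $\ell$ with respect to $\ddot y$ and the accelerations of the vertices. It vanishes by \eqref{eq:mainprobe}, so Step 2 gives $\ddot y=0$. This contradiction proves the claim.

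\emph{Step 4: Many cells.} The triples $(y,\dot y,\ddot y)$ form a set of dimension at most $3d_1$. Let $n_1:=3d_1+1$. By Step 3, the parameters of the $n_1$ cells of $\cP_l$ for which some triple with $(\dot y,\ddot y)\neq0$ satisfies all equations form a set of dimension at most $3d_1+15n_1<16n_1$. We choose the parameters outside these sets, for all $l$ and all charts.
\end{proof}

\subsection{Realization of the web}

\begin{proposition}\label{prop:web}
Given $m$ and $L$, there is a family $u_y$, $y=(p,\lambda)$, for the functional $J+\lambda\cdot\bj$, which passes through a solution $Q$ at a point $y_0=(p_0,0)$ and has the following properties:
\begin{itemize}
\item[(a)] Its sources include fixed functions $e_1,\dots,e_{15}\in C^\infty_c(B')$ such that the map $X\mapsto(\langle e_a,\delta_XQ\rangle)_a$ is an isomorphism. The level sets of $(\langle e_a,u_y\rangle)_a$ are again called slices.
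\item[(b)] $Q^2dx^2$ has $L$ sets $\cP_1,\dots,\cP_L$ of nondegenerate simple closed geodesics, which are all disjoint and miss the sources. The lengths in each set detect the slice at $y_0$.
\item[(c)] There are $t_j>0$, a sequence $\eps\to0$ and points $y_\eps=(p_\eps,0)\to y_0$ such that
$$d\Big[f+6\eps\sum_{j\in\cP_1}t_j\ell_j^2\Big](y_\eps)=o(\eps).$$
\end{itemize}
\end{proposition}

\begin{proof}
Fix the attachments as in Lemma \ref{lem:detect}. We add necklaces along the carriers, one generation at a time, both to the symmetric family of Proposition \ref{prop:seven} and to the charts. Within a generation all necklaces have the same number of beads. This number is chosen large after the previous ones have been fixed.

For the roots, Proposition \ref{prop:minimizing} applies, by Proposition \ref{prop:seven}(a). Whenever necklaces have been added along a generation, Proposition \ref{prop:reflection} turns all polygons attached to it into nondegenerate closed geodesics. The probes obtained earlier persist, because they miss the new necklaces. The later polygons are defined in the new metric by the same recipe as before. By Propositions \ref{prop:family}(a) and \ref{prop:reflection}, all lengths change arbitrarily little in $C^2$, as functions of the parameters and the phases.

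To pass to the next generation we must check the hypothesis of Proposition \ref{prop:minimizing}. Let $O$ be the set where the phases just introduced are less than a small constant. The set $\cK$ of minimizers is periodic in these phases, with arbitrarily small period. The sum of the squared lengths of the next generation is strictly convex in them, and its minimum is at the balanced phases. So its minimizers on $\cK\cap O$ form a nonempty compact set, on which the phases are arbitrarily close to the balanced ones.

After the third generation, all probes are closed geodesics. We give weight $1$ to the polygons of generation 4, and a small positive weight to the other members of $\cP_1$. By the argument just given, the minimizers of $\sum_{\cP_1}t_j\ell_j^2$ on $\cK\cap O$ form a nonempty compact set $\cK'$, on which all phases are as close to the balanced ones as we please. By three applications of $(U)$, each solution in $\cK'$ belongs to the family obtained from one of the charts. The phases of the carriers are now part of the variable $p$. Statement (a) holds because the solution is close to the center of the chart in $B'$. Statement (b) follows from Lemma \ref{lem:detect} and the stability of detection.

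Finally, we apply Proposition \ref{prop:minimizing} once more, along $\cP_1$, with $h_j=\eps(t_j+o(1))$. We get solutions in $\X^G$ whose outer parts converge, along a sequence, to a solution $Q$ in $\cK'$. In the family through $Q$, these outer parts are the functions $\tilde u_{y_\eps}$ for $\cR=\sum\cF_j$. Their residual $s$ is zero, and $\bj$ vanishes on them by \eqref{eq:vanishing}. So $\Theta[\cR](y_\eps)=0$, and (c) follows from \eqref{eq:Theta}.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (c) implies (b), and (b) implies (a) by Proposition \ref{prop:poho}. Assume (a). Take $\mathcal B$ and $q$ as in Lemma \ref{lem:runge}, and $m\geq\max\{1,\deg q\}$. We apply Proposition \ref{prop:web} with $L=15m+10$ and translate $x_*$ to the origin. Set
$$\Phi_j:=6\ell_j^2,\qquad\rho:=\eps^3,\qquad\eta:=\eps^{3m+2},\qquad q_\eps(x):=\eta\,q(x/\rho).$$
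The coefficients of $q_\eps$ are $O(\eps^2)$. We work in the slice through $y_\eps$, with coordinates $(p,\lambda)$.

\emph{Step 1: Nondegeneracy.} Detection has two consequences. First, taking curves with zero velocity, we see that the differentials $d\Phi_j(y_0)$, $j\in\cP_l$, span the cotangent space. Second, for every $\dot p\neq0$ there are numbers $\sigma_j$, $j\in\cP_1$, such that
\begin{equation}\label{eq:second}
\sum\sigma_j\,d\Phi_j(y_0)=0\qquad\text{and}\qquad\sum\sigma_j\,\partial_p^2\Phi_j(y_0)(\dot p,\dot p)\neq0 .
\end{equation}
Otherwise, the vector $(\partial_p^2\Phi_j(\dot p,\dot p))_j$ could be cancelled by an acceleration.

Passing to a subsequence, the eigenvectors of $\eps^{-1}\partial_p^2f(y_\eps)$ converge, and its eigenvalues converge in $[-\infty,\infty]$. Let $\mathcal V$ be the span of the limit eigenvectors with finite eigenvalues, and let $\mathsf H$ be the limit form on $\mathcal V$. Among the positive weights $t_j'$ with $\sum(t_j'-t_j)d\Phi_j(y_0)=0$, choose one for which the form $\mathsf H+\sum t_j'\partial_p^2\Phi_j(y_0)$ has maximal rank on $\mathcal V$. If it had a null vector $\dot p\neq0$, adding a small multiple of the $\sigma_j$ in \eqref{eq:second} would increase the rank. So it is nondegenerate. Replacing $t_j$ by $t_j'$, we keep Proposition \ref{prop:web}(c) and obtain
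\begin{equation}\label{eq:inverse}
\Big\|\Big(\partial_p^2\Big[f+\eps\sum_{\cP_1}t_j\Phi_j\Big](y_\eps)\Big)^{-1}\Big\|\leq\frac C\eps .
\end{equation}

\emph{Step 2: Choice of the numbers of beads.} Set $t_j:=1$ for $j\notin\cP_1$, and
$$\eps_l:=\eps^{1+(l-1)/5},\qquad\tau_l:=\sum_{j\in\cP_l}t_j\,d\Phi_j(y_\eps),\qquad\tau_{L+1}:=0 .$$
Let $\Theta_l$ be the form $\Theta[\cR]$, where $\cR$ is the sum of the fluxes $\cF_j(\cdot,0)$ over $\cP_1\cup\dots\cup\cP_l$. We choose the integers $k_j$ inductively, so that
\begin{equation}\label{eq:tuning}
\Theta_l(y_\eps)+\eps_{l+1}\tau_{l+1}=q_\eps\cdot d\lambda+o(\eps_{l+1}).
\end{equation}
For $l=0$ this is Proposition \ref{prop:web}(c). Assume it for $l-1$. As the $d\Phi_j$, $j\in\cP_l$, span the cotangent space, there are numbers $\sigma_j=\eps_l(t_j+o(1))$ such that
$$\Theta_{l-1}(y_\eps)+\sum_{j\in\cP_l}\sigma_j\,d\Phi_j(y_\eps)+\eps_{l+1}\tau_{l+1}=q_\eps\cdot d\lambda .$$
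Take $k_j:=\lfloor1/\sigma_j\rfloor$. By \eqref{eq:Theta} and Proposition \ref{prop:local}(b), the resulting error is $O(\eps_l^{1.4}+\eps\eps_l)=o(\eps_{l+1})$. This proves \eqref{eq:tuning}.

In particular, $\Theta_L(y_\eps)=q_\eps\cdot d\lambda+o(\eps\eta)$. Moreover, $\Theta_L=d[f+\eps\sum_{\cP_1}t_j\Phi_j]+o(\eps)$ in $C^1$. By \eqref{eq:inverse}, the $p$-components of $\Theta_L$ vanish at a point $(p^*,0)$ at distance $o(\eta)$ from $y_\eps$. There the residual annihilates the tangent space of the slice, so it is a combination of $e_1,\dots,e_{15}$, and the $\lambda$-component of $\Theta_L$ is $\bj$. Thus the corresponding function $u^*$ satisfies
\begin{equation}\label{eq:ustar}
J'(u^*)+\sum_j\cF_j(u^*,0)\in\mathrm{span}\{e_1,\dots,e_{15}\},\qquad\bj(u^*)=q_\eps+o(\eta).
\end{equation}
By \eqref{eq:inverse}, the linearization of the first relation, with the values $\langle e_a,u\rangle$ held fixed, has an inverse of norm $O(1/\eps)$.

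Let $\mathsf T$ be the Taylor polynomial of degree $m$ of $u^*$ at $0$. On balls of radius $O(\rho)$ we have $u^*=\mathsf T+O(\rho^{m+1})=\mathsf T+o(\eta)$. Since $-\Delta\mathsf T$ is a truncation of $\mathsf T^3$, the nonharmonic part of $\mathsf T(\rho\,\cdot)$ is $O(\rho^2)$ times the size of $\mathsf T(\rho\,\cdot)$. Hence
\begin{equation}\label{eq:blowup}
\eta^{-1}u^*(\rho\,\cdot)\to q\qquad\text{locally uniformly in }\R^4 .
\end{equation}

\emph{Step 3: Insertion of the hole.} For $X\in\mathcal B$, set $K_X:=\rho\,e^XK$. Given $u$ close to $Q$, let $v$ be the solution in $B_*$ with the boundary values of $u$. Let $U$ be the solution in $B_*\smallsetminus K_X$ which has the same values on $\partial B_*$ and vanishes on $\partial K_X$. As $B_*$ is small, the contraction principle gives $U$, holomorphically in $u$ and smoothly in $X$, and
$$|U-v|\leq C\,\frac{\rho^2}{(\rho+|x|)^2}\,\sup_{K_X}|v| .$$
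So the flux $\cF_0(u,X):=\partial_\nu(U-v)\,dS|_{\partial B_*}$ and its derivatives in $u$ are $O(\rho^2)$. At $u^*$ the flux is $O(\rho^2\eta)$, by \eqref{eq:blowup}.

By Proposition \ref{prop:local}(d), a change of the phases $\phi=(\phi_j)$ changes the fluxes $\cF_j$ by $O(e^{-c/\eps})$. Hence, for all $\phi$ and all $X\in\mathcal B$, the implicit function theorem gives $u=u^*+O(\rho^2\eta/\eps)$, with the same values $\langle e_a,u\rangle$, such that
$$J'(u)+\cF_0(u,X)+\sum_j\cF_j(u,\phi_j)\in\mathrm{span}\{e_1,\dots,e_{15}\}.$$
Inserting the hole and the necklaces, we get a function $U=U_{\phi,X}$ on $\Sp^4\smallsetminus K_X$. It vanishes on $\partial K_X$ and satisfies
\begin{equation}\label{eq:almost}
-\Delta U-U^3=\sum_{a=1}^{15}c_ae_a+\sum_j\mu_je^{(j)},
\end{equation}
where $e^{(j)}$ is the source of the $j$-th necklace and $\mu_j=O(e^{-c/\eps})$. Since $u-u^*=o(\eta)$, it follows from \eqref{eq:blowup} that $\eta^{-1}U(\rho\,\cdot)\to q-w_X$, locally in $C^1$ up to the boundary. Here $w_X$ is the minimizer for $\Cp_q(e^XK)$.

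\emph{Step 4: The multipliers vanish.} Let $I(\phi,X)$ be the energy of $U_{\phi,X}$. Suppose that a variation of $(\phi,X)$ moves $\partial K_X$ with velocity $Y\in\mathfrak g$. As the values $\langle e_a,U\rangle$ are constant, Hadamard's formula gives
\begin{equation}\label{eq:hadamard}
dI=\frac12\int_{\partial K_X}|\partial_\nu U|^2\,Y\cdot\nu+\sum_j\mu_j\langle e^{(j)},dU\rangle,
\end{equation}
where $\nu$ points out of $K_X$. In the same way, if $\partial(e^XK)$ moves with velocity $Y$, the variation of $\Cp_q(e^XK)$ is $\int|\partial_\nu(q-w_X)|^2\,Y\cdot\nu$. Therefore, uniformly in $(\phi,X)$,
$$I(\phi,X)-I(\phi,0)=\tfrac12\rho^2\eta^2\big(\Cp_q(e^XK)-\Cp_q(K)+o(1)\big).$$
The function $I$ is periodic in $\phi$. So, by Lemma \ref{lem:runge}, it attains its minimum at a point $(\phi,X)$ with $X$ in the interior of $\mathcal B$.

By Proposition \ref{prop:local}(d), $\partial_\phi u$ is exponentially small and the matrix $\langle e^{(i)},\partial_{\phi_j}U\rangle$ is invertible. So \eqref{eq:hadamard} shows that all $\mu_j$ vanish at the minimum. It then shows that $\int_{\partial K_X}|\partial_\nu U|^2\,Y\cdot\nu=0$ for the velocities $Y$ produced by varying $X$. Together with the fields tangent to $\partial K_X$, these span $\mathfrak g$, because $\mathcal B$ is small. Now \eqref{eq:poho} and \eqref{eq:almost} give
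$$\sum_ac_a\langle e_a,\delta_YU\rangle=0\qquad\text{for all }Y\in\mathfrak g .$$
As $U\to Q$ in $B'$, Proposition \ref{prop:web}(a) implies that all $c_a$ vanish.

So $U$ solves the Dirichlet problem in $\Sp^4\smallsetminus K_X$. This domain is a conformal image of $\Omega$, and $U$ yields a solution to \eqref{eq:problem}. It changes sign near each bead. Its energy tends to infinity as $\eps\to0$, because the number of beads does. The proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
We show that a conformally starshaped domain is contractible. Let $F_t$ be the flow of $-X$ on $\Sp^4$. For $t>0$ it maps $\Omega$ into itself, and the spherical volume of $F_t(\Omega)$ is nonincreasing and not constant. So $F_t$ does not return close to the identity as $t\to\infty$, and hence it is not relatively compact in the M\"obius group.

Therefore there are $t_n\to\infty$ and points $x_\pm$ such that $F_{t_n}^{\pm1}\to x_\pm$ locally uniformly in $\Sp^4\smallsetminus\{x_\mp\}$. The complement of $\Omega$ is closed and is mapped into itself by $F_{t_n}^{-1}$, so it contains $x_-$. Thus the flow deforms every compact subset of $\Omega$, within $\Omega$, into an arbitrarily small neighborhood of $x_+\in\overline\Omega$. As $\Omega$ is smooth, its intersection with a small ball about $x_+$ is contractible. So all homotopy groups of $\Omega$ vanish, and $\Omega$ is contractible.
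\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:system}]
The first assertion is Proposition \ref{prop:poho}. For the second one, set $t:=(\mu_2+\lambda\beta r^\alpha)^{-1/2}$. As observed in \cite[Lemma 4.1]{cf}, $(rtw,tw)$ solves \eqref{eq:system} whenever $w$ solves \eqref{eq:problem}. So the result follows from Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{Appendix. The energy of a chain of charges}

We compare the function $\cE$ defined in \eqref{eq:E} with
$$\cE_\infty(a,\gamma):=\int_0^1\Big(a\,v(\gamma)-\frac{\pi^2}6\,\frac{a^2}{\gamma'^2}\Big)ds .$$
With respect to $a$, this functional has the nondegenerate critical point $a=\frac3{\pi^2}v\gamma'^2$, with value $\frac3{2\pi^2}\int v^2\gamma'^2$. So its critical points correspond to the closed geodesics of $v^2dx^2$, and the kernel of its Hessian corresponds to their periodic Jacobi fields.

\begin{lemma}\label{lem:consistency}
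Let $a$ be an analytic function and $\gamma$ an analytic embedding, both defined on $\R/\Z$. At the configuration $(a(ih),\gamma(ih))_i$, the derivative of $\cE$ with respect to $(a_i,x_i)$ differs by $O(h)$ from the Euler-Lagrange expression of $\cE_\infty$ at $s=ih$. This holds uniformly for nearby complex analytic data, so it may be differentiated with respect to the data.
\end{lemma}

\begin{proof}
The interaction terms of this derivative have the form $h^2\sum_{n=1}^{k-1}g(nh)$, where $g$ is $1$-periodic and analytic, except for poles of order at most $3$ at the integers. The odd part of $g$ does not contribute, and its even part is $ct^{-2}+O(1)$ for $|t|\leq\frac12$. So the sum equals $\frac{\pi^2}3c+O(h)$. By the same computation, $h\cE\to\cE_\infty$ uniformly for nearby complex data. Differentiating this relation identifies the limit.
\end{proof}

For a variation $Z=(\dot a_i,\dot x_i)_i$ set
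\begin{equation}\label{eq:norm}
\|Z\|^2:=h\sum_i\Big(|\dot a_i|^2+|\dot x_i|^2+\Big|\frac{\dot x_{i+1}-\dot x_i}h\Big|^2\Big).
\end{equation}
For a vector field $Y$ along $\gamma$ write $\langle Y,Z\rangle:=h\sum_iY(ih)\cdot\dot x_i$. We use the notation $\mathcal D$ and $\bz^0$ from the proof of Proposition \ref{prop:local}.

\begin{lemma}\label{lem:hessian}
The form $h\cE''$ is bounded in the norm \eqref{eq:norm}, uniformly in $k$ and on $\mathcal D$. If $Y_1,\dots,Y_d$ is a basis of the periodic Jacobi fields of $\gamma$, then, for $v=Q$ and large $k$,
$$\|Z\|+|\mu|\leq C\Big\|h\cE''(\bz^0)Z-\sum_l\mu_l\langle Y_l,\cdot\,\rangle\Big\|_*+C\sum_l|\langle Y_l,Z\rangle|$$
for all $Z$ and all $\mu\in\R^d$, where $\|\cdot\|_*$ is the dual norm. In the symmetric situation of Proposition \ref{prop:minimizing}, the same holds for invariant $Z$, with a basis of the invariant Jacobi fields.
\end{lemma}

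\begin{proof}
For $1\leq n\leq k/2$, the Hessian of the interaction between the beads $i$ and $i+n$ is bounded by
$$Cn^{-2}\Big(|\dot a_i|^2+|\dot a_{i+n}|^2+\Big|\frac{\dot x_{i+n}-\dot x_i}{nh}\Big|^2\Big).$$
By Jensen's inequality, $h\cE''$ is bounded, and the terms with $n>n_0$ contribute $O(1/n_0)$.

Suppose that the estimate fails, and take $\|Z_k\|+|\mu_k|=1$ such that the right-hand side tends to zero. After interpolation, a subsequence converges weakly in $L^2\times H^1\times\R^d$ to some $(Z,\mu)$. Testing with trigonometric polynomials and using Lemma \ref{lem:consistency}, we get $\cE_\infty''Z=\sum\mu_lY_l$ and $\langle Y_l,Z\rangle=0$. Pairing with the kernel gives $\mu=0$, and then $Z=0$. In particular, the position components of $Z_k$ tend to zero uniformly.

Write $\dot a_i=a_i^0\alpha_i$. Let $(\sigma_i,\eta_i)\in\R\times\R^3$ be the components of $\dot x_i/|\gamma'|$ in a smooth periodic orthonormal frame whose first vector is tangent to $\gamma$. On weakly null sequences, all terms which contain an undifferentiated position component tend to zero. For $n\leq n_0$ we may freeze the coefficients, and $(a^0)^2/\gamma'^2$ is constant along $\gamma$. So, on pairs of weakly null sequences, $h\cE''(\bz^0)$ agrees up to $o(1)$ with a nonzero multiple of the bilinear form associated with
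$$h\sum_i\sum_{n\geq1}\frac1{n^2}\Big[\alpha_i\alpha_{i+n}-2(\alpha_i+\alpha_{i+n})\frac{\sigma_{i+n}-\sigma_i}{nh}+3\Big(\frac{\sigma_{i+n}-\sigma_i}{nh}\Big)^2-\Big|\frac{\eta_{i+n}-\eta_i}{nh}\Big|^2\Big].$$
The $\eta$-part is negative and controls the first differences of $\eta$. On the Fourier mode $\theta\in(0,2\pi)$, the part in $(\alpha,\sigma/h)$ is a Hermitian matrix with diagonal entries $\mathsf a$, $6\mathsf c$ and off-diagonal entries $\pm2\mathrm i\mathsf b$. With $w:=\theta(2\pi-\theta)$,
$$\mathsf a=\sum_{n\geq1}\frac{\cos n\theta}{n^2}=\frac{2\pi^2-3w}{12},\qquad\mathsf b=\sum_{n\geq1}\frac{\sin n\theta}{n^3}=\frac{w(\pi-\theta)}{12},$$
$$\mathsf c=\sum_{n\geq1}\frac{1-\cos n\theta}{n^4}=\frac{w^2}{48}.$$
Its determinant is
$$6\mathsf a\mathsf c-4\mathsf b^2=-\frac{w^2(2\pi^2+w)}{288}.$$
Since $w$ is comparable to $|\mathrm e^{\mathrm i\theta}-1|$, the symbol is uniformly invertible in terms of $\alpha$ and of the difference quotients of $\sigma$ and $\eta$.

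Let $Z_k'$ be obtained from $Z_k$ by applying the sign of this symbol to each nonzero mode and discarding the zero mode. It is bounded and weakly null. As the zero mode of $Z_k$ tends to zero,
$$o(1)=h\cE''(\bz^0)(Z_k,Z_k')\geq c\|Z_k\|^2-o(1).$$
This is a contradiction. In the symmetric situation the weak limit is invariant, and the same argument applies.
\end{proof}

\end{document}
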